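\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Bd}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\I}{\mathbf I}
\newcommand{\mass}{\mathbf M}
\newcommand{\del}{\partial}
\newcommand{\x}{\times}
\newcommand{\co}{\colon\thinspace}
\newcommand{\St}{\operatorname{St}}

\begin{document}
\title[Maps with many crossing singularities]
{Manifolds on which all maps of codimension $-1$ have many singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq 2$ we construct a closed negatively curved
$(m+1)$-manifold and a tower of $s$-sheeted coverings of it with the
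following property. The critical values of any generic map of such a
covering to $\R^m$ divide $\R^m$ into at least $cs^m$ regions, and if
the map has only Morin singularities, then it has at least $cs^m$
$m$-fold crossings. The order $s^m$ is the largest possible. For $m=2$
this is a theorem of Gromov. For $m=3$ we obtain hyperbolic
$4$-manifolds on which the minimal number of triple points of a stable
map to $\R^3$ is comparable to the cube of the volume.
\end{abstract}

\maketitle

\section{Introduction}

The critical values of a generic smooth map from a closed manifold to
$\R^m$ form a singular hypersurface. How complicated does this
hypersurface have to be for a given source manifold? Finite coverings
give a natural scale for the question. If we lift a fixed map to an
$s$-sheeted covering and perturb it, we see $s$ copies of one
hypersurface in general position, and these can have about $s^m$ points
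of multiplicity $m$. The problem is to decide whether some other map
always does much better.

For maps of $3$-manifolds to the plane the answer is known. Costantino
and Thurston \cite{CT} bounded the number of crossings from below by a
multiple of the Gromov norm, and on hyperbolic manifolds they found
maps for which this number is at most quadratic in the norm. Kalm\'ar
and Stipsicz \cite{KS} constructed an explicit stable map from any
integral surgery diagram, with a number of crossings at most quadratic
in the size of the diagram. Gromov \cite{Gr09} proved that the square
cannot be avoided: on expanding $s$-sheeted coverings of a closed
hyperbolic $3$-manifold, every generic map to the plane has at least
$cs^2$ crossings. For maps of $(m+1)$-manifolds to $\R^m$ with
$m\geq3$, the lower bounds known to us come from the simplicial volume
\cite{Gr09}, and they are only linear in $s$.

In this paper we show that the correct order is $s^m$ in every dimension.

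We first fix the terminology. A smooth map $F\co M^{m+1}\to Y^m$ is
\emph{generic} if it is multi-transverse to the canonical Thom--Mather
stratification of the jet space \cite{GWPL}. For closed $M$ such maps
form an open dense set. The map $F$ is a \emph{Morin map} if at each
critical point it has a local form
\begin{equation}\label{eq:morin}
(u_1,\dots,u_{m-1},x,z)\mapsto
\Big(u_1,\dots,u_{m-1},\;x^{k+1}+\sum_{j=1}^{k-1}u_jx^j\pm z^2\Big)
\end{equation}
with $1\leq k\leq m$. The points with $k=1$ are the \emph{folds}, a fold
is \emph{indefinite} if the sign is negative, and a \emph{fold map} has
no other critical points than folds. For $m\leq3$ the generic maps are
the stable maps, and all of them are Morin maps.

\begin{defn}
Let $F\co M^{m+1}\to Y^m$ be a generic map of a closed manifold, and let
$\Sigma(F)\subset Y$ be its set of critical values.
\begin{itemize}
\item ${\rm r}(F)$ is the number of \emph{regions} of $F$, that is, of
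connected components of $Y-\Sigma(F)$.
\item ${\rm v}(F)$ is the least number of $0$-dimensional strata in a
Whitney stratification of $\Sigma(F)$ with connected strata.
\item ${\rm d}(F)$ is the number of \emph{$m$-fold crossings} of $F$, that is, of
values whose fiber contains $m$ critical points. At such a value the
images of $m$ sheets of folds cross transversally.
\end{itemize}
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
For every $m\geq2$ there are a closed oriented negatively curved
Riemannian manifold $X$ of dimension $m+1$, a constant $c>0$, and a
tower of connected $s_i$-sheeted coverings $X_i\to X$ with
$s_i\to\infty$, such that the following holds. Suppose that the closed
oriented $(m+1)$-manifold $M$ has a map of nonzero degree to $X_i$, for
example $M=X_i$. Let $Y$ be $\R^m$ or any closed connected oriented
$m$-manifold, and let $F\co M\to Y$ be a generic map. Then
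\begin{enumerate}[\rm (1)]
\item ${\rm r}(F)\geq c\,s_i^m$,
\item ${\rm v}(F)\geq c\,s_i^m$, and
\item if $F$ is a Morin map, in particular if $m\leq3$, then
${\rm d}(F)\geq c\,s_i^m$, even if we count only the crossings of $m$
indefinite folds.
\end{enumerate}
\end{thm}

No tower of coverings can force more regions or more crossings, because
the general position count mentioned above can be made rigorous.

\begin{thm}\label{upper}
For every closed $(m+1)$-manifold $M$ there is a constant $C$ such that
every $s$-sheeted covering of $M$ has a generic map $F$ to $\R^m$ with
${\rm r}(F)+{\rm d}(F)\leq Cs^m$. If $M$ has a fold map to $\R^m$, then
$F$ can be chosen to be a fold map.
\end{thm}

\begin{rem}\noindent
\begin{enumerate}
\item For $Y=\R^m$, Alexander duality gives
$b_{m-1}(\Sigma(F))={\rm r}(F)-1$. So the Betti numbers of $\Sigma(F)$
must grow like $s_i^m$, although those of $X_i$ grow at most linearly.
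\item Some restriction on the two dimensions is needed. By \cite{BS},
every closed oriented $4$-manifold has a stable map to the plane with
no crossings.
\item We count all crossings, whether or not their critical points lie
on one component of the fiber. Our results do not decide whether the
minimal number of non-simple singularities on a $3$-manifold, or its
shadow complexity \cite{CT}, is linear in the Gromov norm.
\end{enumerate}
\end{rem}

The manifold $X$ can be replaced by explicit ones. Following Gaifullin
\cite{Ga}, a closed connected oriented manifold is a
\emph{URC-manifold} if every closed connected oriented manifold of the
same dimension receives a map of nonzero degree from one of its finite
coverings. By \cite{Ga}, this holds in every dimension for the Tomei
manifold of isospectral symmetric tridiagonal matrices. It also holds
for the closed oriented hyperbolic $4$-manifolds commensurable with the
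reflection orbifold of the right-angled $120$-cell.

\begin{cor}\label{urc}
Every smooth URC-manifold of dimension $m+1\geq3$ has connected
$s_i$-sheeted coverings with $s_i\to\infty$ whose generic maps satisfy
{\rm (1)--(3)} of Theorem~\ref{main} for some $c>0$.
\end{cor}

The Tomei manifold is stably parallelizable \cite{DJ}, so it has a fold
map to $\R^m$ \cite{El}. On these coverings of it, the minimal number of
$m$-fold crossings of a generic fold map is therefore of exact order
$s_i^m$, for every $m\geq 2$.

In dimension four we also get a bound for diagrams. Every closed
oriented $4$-manifold is a simple branched covering of $S^4$ along an
embedded surface \cite{IP}. Such a surface is drawn by a generic
projection from $\R^4$ to $\R^3$, and the triple points of the
projection play the role of the crossings of a link diagram.

\begin{cor}\label{four}
There are closed hyperbolic $4$-manifolds $M_i$ of volumes
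$V_i\to\infty$, and constants $c,C>0$, such that
\begin{itemize}
\item the minimal number of triple points of a stable map
$M_i\to\R^3$ lies between $cV_i^3$ and $CV_i^3$;
\item if $M_i\to S^4$ is a simple covering of any degree, branched along
a smoothly embedded surface, then every diagram of this surface has at
least $cV_i^3$ triple points.
\end{itemize}
\end{cor}

Here is the idea of the proof of Theorem~\ref{main}. A regular fiber of
$F$ is a link, and we pull it tight to a sum of closed geodesics in
$X_i$. This cycle depends only on the region, and neighboring regions
give cycles that differ by the boundary of a chain of bounded area. So
$F$ defines a homologically nontrivial $m$-dimensional family in the
space of $1$-cycles of $X_i$, with at most ${\rm r}(F)$ vertices. We
construct $X_i$ so that this space maps to the space of cocycles of a
high-dimensional expander, which is locally contractible up to a scale
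proportional to $s_i$. A systolic inequality in that space then forces
about $s_i^m$ vertices.

Several of these ingredients have earlier sources. Spaces of cycles and
cocycles were used to study maps in \cite{Gr09, Gr10}, and \cite{DKW}
recasts that method in terms of chain homotopies. Our systolic argument
follows the filling radius argument of \cite{Gr83}, in a discrete form
based on \cite{Pa, ABHK}. Sparse chain complexes were realized by
manifolds, by another method and for another purpose, in \cite{FH}.

\section{Preliminaries}

This section collects the tools for the proof. Throughout, $m\geq2$ and
$n=m+1$. We need very little from singularity theory.

\begin{defn}
A smooth map $F\co M^{n}\to Y^m$ of a closed manifold is
\emph{$E$-tame} if each fiber is a disjoint union of finitely many
circles of regular points and a finite graph with at most $E$ edges,
whose vertices are the critical points in the fiber.
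\end{defn}

\begin{lem}[Fibers of generic maps]\label{tame}
There is $E=E(m)$ such that every generic map $M^n\to Y^m$ of a closed
manifold is $E$-tame. For a generic Morin map, the vertices of the
fibers have valence at most $4$.
\end{lem}
\begin{proof}
A fiber of a generic map contains at most $m$ critical points. At each
of them the germ of the map is contact equivalent to its Taylor
polynomial of an order that depends only on $m$, see \cite{GWPL}. So
the fiber is locally diffeomorphic to a real algebraic set of bounded
degree, which is a smooth curve away from the critical point. Such a
set is locally a cone over a bounded number of points. In the case
\eqref{eq:morin} it is $\{x^{k+1}\pm z^2=0\}$, which has $0$, $2$ or $4$
half-branches.
\end{proof}

For a simplicial cochain $z$, let $|z|$ be the number of simplices on
which $z$ is nonzero. The next statement is the cosystolic expansion of
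Ramanujan complexes. It is due to Evra and Kaufman \cite{EK} for
coefficients in $\Z/2$, and to Kaufman and Mass \cite{KM} for all
abelian coefficient groups; see also \cite{DD}.

\begin{lem}[Filling small cocycles]\label{hdx}
There are a contractible locally finite simplicial complex $\Bd$, a
group $G$ acting on it freely, simplicially and cocompactly, normal
subgroups $G=G_0\supset G_1\supset\cdots$ of finite indices
$s_i\to\infty$, and constants $\mu,C_0>0$, with the following property.
The quotients $K_i=G_i\backslash\Bd$ are simplicial complexes, and if
$z\in C^k(K_i;\Z)$ is a cocycle with $0\leq k\leq m-1$ and
$|z|\leq\mu s_i$, then $z=\delta w$ for some $w$ with $|w|\leq C_0|z|$.
For $k=0$ this means that $z=0$.
\end{lem}

One takes for $\Bd$ the building of ${\rm PGL}_{m+3}(\mathbb F_q((t)))$
with $q$ large, and for $K_i$ the congruence quotients of \cite{LSV}
along the high powers of a fixed ideal. The cited theorems use
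normalized weights on the simplices. These are comparable to $1/s_i$,
since $K_i$ covers $K_0$.

We write $\I_k(X)$ for the group of integral $k$-currents in a closed
Riemannian manifold $X$, and $\mass$ for the mass. If $X$ is smoothly
triangulated, then its integral simplicial chains are such currents. We
use the Federer--Fleming deformation theorem in the following form, see
\cite[Theorem~A.2]{BWY}.

\begin{lem}[Deforming currents]\label{ff}
Let $X$ be a smoothly triangulated closed Riemannian manifold. There is
a constant $C_1$ such that the following holds in every finite covering
of $X$. If $c$ is an integral current of positive dimension and
$\del c$ is a simplicial chain, then $c=P+\del R$, where $P$ is a
simplicial chain, $R$ is an integral current and
$\mass(P)+\mass(R)\leq C_1\mass(c)$.
\end{lem}

Let $H$ be a complete simply connected $n$-manifold of sectional
curvature at most $-1$. An ordered list $p_0,\dots,p_k\in H$ spans a
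\emph{straight simplex} $\Delta^k\to H$, defined inductively as the
geodesic cone from $p_k$ over the simplex of $p_0,\dots,p_{k-1}$. This
map is Lipschitz, it is natural under isometries, and its faces are the
straight simplices of the sublists. For $2\leq k\leq n$ its
$k$-dimensional volume is at most a constant $\Lambda=\Lambda(n)$, see
\cite{IY}. The volume is zero if all $p_j$ lie on one geodesic. It is
also zero if two consecutive points coincide, since the image is then
the image of a face.

The next lemma adapts the argument of \cite[Section~2]{ABHK}, which is
a discrete version of \cite{Pa}. By a component of a set of vertices of
a graph we mean a component of the induced subgraph.

\begin{lem}[Coloring vertices]\label{color}
Let $W$ be a set of vertices of a finite connected graph $L$, and let
$r\geq0$ be an integer with $|W|<\binom{r+m}{m}$. Then $W$ is a disjoint
union of $m$ sets, all of whose components have diameter at most $2r$
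in the path metric of $L$.
\end{lem}
\begin{proof}
Put $W_0=W$. Given $W_k$, choose a smallest subset
$W_{k+1}\subset W_k$ such that all components of $W_k-W_{k+1}$ have
diameter at most $2r$. We have to show that $W_m$ is empty. Suppose
that $x\in W_m$, and let $B_j$ and $S_j$ be the closed ball and the
sphere of radius $j\leq r$ around $x$.

Replace $W_{k+1}$ by $(W_{k+1}-B_j)\cup(W_k\cap S_j)$. A component of
the complement of this set in $W_k$ avoids $S_j$. So it lies either in
$B_j$ or in a component of $W_k-W_{k+1}$, and its diameter is at most
$2r$. By minimality, $|W_{k+1}\cap B_j|\leq|W_k\cap S_j|$. Summing these
inequalities, we get
\[
|W_k\cap B_j|\geq\sum_{l=0}^{j}|W_{k+1}\cap B_l|\qquad(0\leq j\leq r).
\]
Since $|W_m\cap B_j|\geq1$, induction gives
$|W_{m-k}\cap B_j|\geq\binom{j+k}{k}$. For $k=m$ and $j=r$ this
contradicts the assumption.
\end{proof}

Finally, we show that a cycle in an equivariant chain complex comes,
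up to a multiple, from a negatively curved manifold. A subscript $G$
denotes coinvariants.

\begin{lem}[Realizing chain complexes]\label{realize}
Let $G$ and $\Bd$ be as in Lemma~\ref{hdx}. Let $D$ be a chain complex
of free $\Z G$-modules which is zero outside the degrees $1,\dots,n$,
and let $z\in(D_n)_G$ be a cycle. Then there are a smoothly triangulated
closed connected oriented $n$-manifold $X$ of sectional curvature at
most $-1$, a connected regular covering $\widehat X\to X$ with deck
group $G$, and an equivariant chain map
$\varphi\co C_*(\widehat X)\to D$, such that $\varphi_G[X]=\kappa z$ for
an integer $\kappa\neq0$.
\end{lem}
\begin{proof}
Let $A$ be the simplicial rational vector space which corresponds to
$D_\Q=D\otimes\Q$ under the Dold--Kan correspondence. The group $G$
acts on $A$. The realization $|A|$ is connected because $D_0=0$, and
$\pi_*|A|=H_*(D_\Q)$. The linear extension $\Q[A]\to A$ of the identity
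induces a surjective equivariant chain map
\[
\epsilon\co C_*(|A|;\Q)\to D_\Q
\]
on the cellular chains. Let $N$ be its kernel. The doubling map
$a\mapsto2a$ of $A$ induces an equivariant chain map $\Psi$ with
$\epsilon\Psi=2\epsilon$.

By the Milnor--Moore theorem, $H_*(|A|;\Q)$ is the free graded
commutative algebra $\bigoplus_{j\geq0}{\rm Sym}^j\pi_*|A|$. The map
$\Psi$ acts on the $j$-th summand by $2^j$. Hence $\epsilon_*$ vanishes
on the summands with $j\neq1$. On the summand with $j=1$ it is an
isomorphism, since it is a left inverse of the Hurewicz map. It follows
that $H_*(N)=\bigoplus_{j\neq1}{\rm Sym}^j\pi_*|A|$.

Put $Z=(\Bd\x|A|)/G$, and let $P=C_*(\Bd)$, a free resolution of $\Z$
over $\Z G$. Since $D$ is free, $P\otimes_GD_\Q\to(D_\Q)_G$ is an
isomorphism on homology. So we have an exact sequence
\[
H_n(Z;\Q)\longrightarrow H_n\big((D_\Q)_G\big)\longrightarrow
H_{n-1}(P\otimes_GN).
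\]
The image of the second map lies in the kernel of $\Psi-2$. On the
other hand, the spectral sequence with $E^2_{ab}=H_a(G;H_b(N))$ shows
that the last group is annihilated by a finite product of operators
$\Psi-2^j$ with $j\neq1$. Thus the second map is zero, and $z$ is the
image of a class in $H_n(Z;\Q)$.

By Thom's theorem \cite{Th}, a nonzero multiple of this class is
represented by a map $X'\to Z$ of a closed oriented smooth manifold.
Taking connected sums, and adding copies of $S^1\x S^{n-1}$ mapped to
loops in $Z$, we make $X'$ connected and $\pi_1X'\to G$ surjective. By
Ontaneda's theorem \cite{On}, there is a map of degree one $X\to X'$ from
a closed connected oriented Riemannian manifold of curvature at most
$-1$. This map is surjective on fundamental groups. Triangulate $X$,
make the map $X\to Z$ cellular, and let $\widehat X$ be the pull-back of
$\Bd\x|A|$. The composition
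\[
C_*(\widehat X)\to C_*(\Bd\x|A|)\to C_*(|A|;\Q)
\stackrel{\epsilon}{\to}D_\Q
\]
takes $[X]$ to a nonzero multiple of $z$ on the coinvariants. As
$C_*(\widehat X)$ is finitely generated over $\Z G$, we can clear the
denominators, and we obtain $\varphi$.
\end{proof}

\section{Proof of the results}

\subsection{The lower bounds}

\begin{proof}[Proof of Theorem~\ref{main}]
The proof has five steps. In the first two we construct the manifolds
$X_i$ and show that a family of $1$-cycles which sweeps out $X_i$ in
bounded steps has many distinct members. In the other three we obtain
such a family from a tame map. Since $\R^m\subset S^m$, and adding the
point at infinity does not change ${\rm r}$, ${\rm v}$ or ${\rm d}$, we
may assume that $Y$ is closed.

\subsection*{Step 1}
We begin by constructing the coverings, together with a chain complex
in which their small cycles can be filled.

Let $D_k=C^{n-k}_c(\Bd;\Z)$ for $1\leq k\leq n$, where the cochains
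have finite support and the differential is $\delta$, and let $D_k=0$
otherwise. These are free $\Z G$-modules. Summation over the orbits
identifies $(D_k)_{G_i}$ with $C^{n-k}(K_i;\Z)$. The constant function
$\mathbf 1\in C^0(K_0;\Z)$ is a cycle of degree $n$ in $D_G$. Apply
Lemma~\ref{realize} to this cycle, and put
$X_i=G_i\backslash\widehat X$. We obtain maps
\[
\varphi_i\co C_k(X_i)\to C^{n-k}(K_i;\Z)\qquad(1\leq k\leq n),
\]
which satisfy $\delta\varphi_i=\varphi_i\del$ in degrees $k\geq2$.
Moreover,
\begin{equation}\label{eq:phi}
\varphi_i[X_i]=\kappa\mathbf 1\qquad\text{and}\qquad
|\varphi_iP|\leq C_2\,\mass(P)
\end{equation}
for all simplicial chains $P$, with $C_2$ independent of $i$. The
equality holds because $\varphi$ commutes with the transfer from $G$ to
$G_i$. The inequality holds because $\widehat X$ has finitely many
orbits of simplices.

Now fix $i$, and glue the currents to the cochains along $\varphi_i$:
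\[
\DD_k=\big(\I_k(X_i)\oplus C^{n-k}(K_i;\Z)\big)\big/
\{(P,-\varphi_iP):P\in C_k(X_i)\}\qquad(1\leq k\leq n).
\]
Put $\DD_{n+1}=0$, and in degrees $k\geq2$ let
$\del[c,w]=[\del c,\delta w]$. The function
\[
\|u\|=\inf\{\mass(c)+|w|:u=[c,w]\}
\]
is symmetric and subadditive. We regard a current $c$ as the element
$[c,0]$ of $\DD$. By \eqref{eq:phi},
\begin{equation}\label{eq:nonzero}
\text{no nonzero multiple of $[X_i]$ vanishes in $\DD_n$.}
\end{equation}

\begin{lem}\label{fill}
There are $\eta,C_3>0$, independent of $i$, with the following
property. If $2\leq k\leq n$ and $u\in\DD_k$ is a cycle with
$\|u\|<t\leq\eta s_i$, then $u=\del u'$ for some $u'$ with
$\|u'\|<C_3t$.
\end{lem}
\begin{proof}
Write $u=[c,w]$ with $\mass(c)+|w|<t$. The condition $\del u=0$ says
that $\del c$ is simplicial and $\delta w=-\varphi_i\del c$.
Lemma~\ref{ff} gives $c=P+\del R$, so $u=[\del R,z]$ with
$z=\varphi_iP+w$. This cochain is a cocycle, and
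$|z|<(C_1C_2+1)t$. For $\eta=\mu/(C_1C_2+1)$, Lemma~\ref{hdx} applies to
$z$, whose degree is $n-k\leq m-1$. If $k<n$, we get $z=\delta w'$ with
$|w'|\leq C_0|z|$, and we take $u'=[R,w']$. If $k=n$, then $R=0$ and
$z=0$, so $u=0$.
\end{proof}

\subsection*{Step 2}
Next we prove the systolic inequality for families of cycles.

\begin{defn}
Suppose that $Y$ is triangulated. A \emph{$B$-sweepout} of $X_i$ is a
chain map $T\co C_*(Y)\to\I_{*+1}(X_i)$ such that $T[Y]$ is a nonzero
multiple of $[X_i]$, and $\mass(T\tau)\leq B$ for all simplices $\tau$
of positive dimension. An $m$-simplex is \emph{nondegenerate} if $T$
takes $m+1$ distinct values at its vertices. Let $W(T)$ be the set of
the values of $T$ at the vertices of nondegenerate $m$-simplices.
\end{defn}

We put no bound on the lengths of the $1$-cycles $T(a)$ at the vertices
$a$, or on the number of simplices of $Y$.

\begin{lem}\label{systolic}
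For every $B$ there is $c_B>0$ such that, for all large $i$, every
$B$-sweepout of $X_i$ satisfies $|W(T)|\geq c_Bs_i^m$. Neither $c_B$ nor
the threshold for $i$ depends on $Y$.
\end{lem}
\begin{proof}
Let $L$ be the graph whose vertices are the distinct values $T(a)$, two
of them being adjacent if they are taken at the ends of an edge of $Y$.
It is connected. If two values have distance $l$ in $L$, then their
difference bounds a $2$-current of mass at most $lB$.

Let $r\geq0$ be the least integer with $|W(T)|<\binom{r+m}{m}$. Divide
$W(T)$ into $m$ sets by Lemma~\ref{color}, and choose a point in each
component of each of these sets. Let $\rho$ send each such component to
its chosen point and fix the other vertices of $L$. Put
$f(a)=\rho(T(a))$. Then $f(a)$ is within distance $2r$ of $T(a)$.

On the vertices of any $m$-simplex the map $f$ is not injective. This
is clear if the simplex is degenerate. Otherwise the $m+1$ values of
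$T$ are pairwise adjacent elements of $W(T)$. Two of them lie in the
same one of the $m$ sets, and hence in the same component. So $f$ is a
simplicial map of $Y$ onto a complex $Y'$ of dimension at most $m-1$,
and $f_*[Y]=0$. Adjacent vertices of $Y'$ have distance at most $4r+1$
in $L$.

We construct a chain map $S\co C_*(Y')\to\DD_{*+1}$ by induction on the
dimension. A vertex of $Y'$ is a $1$-cycle, and $S$ sends it to itself.
An edge is sent to a $2$-current with the required boundary and with
mass at most $(4r+1)B$. If $\sigma$ is a simplex of dimension $j\geq2$,
then $S\del\sigma$ is a cycle in $\DD_j$, and we let $S\sigma$ be its
filling from Lemma~\ref{fill}.

In the same way we construct $h\co C_*(Y)\to\DD_{*+2}$ with
\[
\del h+h\del=T-Sf_*.
\]
For a vertex $a$, let $h(a)$ be a $2$-current of mass at most $2rB$ with
boundary $T(a)-f(a)$. If $\tau$ is a simplex of dimension
$1\leq j\leq m$, then $T\tau-Sf_*\tau-h\del\tau$ is a cycle in
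$\DD_{j+1}$, and we let $h\tau$ be its filling from Lemma~\ref{fill}.

Each of these cycles is a sum of at most $m+3$ earlier terms, and there
are at most $2m$ rounds of filling. Hence there is a constant $C_4$,
depending only on $m$, $B$ and $C_3$, such that all the cycles $u$ to be
filled satisfy $\|u\|<C_4(r+1)$. If $C_4(r+1)\leq\eta s_i$, then both
constructions can be carried out. Since $\DD_{n+1}=0$ and $\del[Y]=0$,
they give $T[Y]=Sf_*[Y]=0$ in $\DD_n$, contrary to \eqref{eq:nonzero}.

Therefore $r+1>\eta s_i/C_4$. For large $i$ we have $r\geq1$, and the
minimality of $r$ gives $|W(T)|\geq\binom{r-1+m}{m}\geq r^m/m!$.
\end{proof}

\subsection*{Step 3}
From now on $F\co M\to Y$ is any $E$-tame map, and $\psi\co M\to X_i$ is
a map of nonzero degree. In this step we attach to every fiber of $F$ a
bounded number of geodesic $1$-cycles in $X_i$.

Write $X_i=\Gamma\backslash H$, where $H$ is the universal covering,
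and let $\widetilde M\to M$ be the pull-back of $H\to X_i$ by $\psi$.
The orientations of $M$ and $Y$ orient the edges and the circles of the
fibers of $F$. A closed curve in $M$ is \emph{essential} if its image
in $X_i$ is not null-homotopic.

Fix $y\in Y$. Choose a small open ball $U_y$ around $y$, and for every
edge and every circle of $F^{-1}(y)$ choose a \emph{box}. This is a
smooth embedding
\[
b\co\overline U_y\x[0,1]\to M\qquad\text{with}\qquad F(b(u,t))=u,
\]
such that $b(\{y\}\x[0,1])$ is a positively oriented arc inside the
given edge or circle. We take the boxes to be disjoint. The boxes on
the edges are called \emph{singular}, and there are at most $E$ of them.

If we remove the interiors of these arcs from $F^{-1}(y)$, finitely
many disjoint compact trees remain, one for each vertex and one for
each circle. They have disjoint connected open neighborhoods over which
$\widetilde M$ is trivial. Since $M$ is compact, we can shrink $U_y$ so
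that these neighborhoods cover
$F^{-1}(U_y)-\bigcup_b b(U_y\x(0,1))$. This set is thus divided into
\emph{pieces}, one for each tree, and each end of a box lies in a
single piece. A closed curve in a piece is not essential. We may also
assume that for each circle of $F^{-1}(y)$, the union of its box and
its piece is a component of $F^{-1}(U_y)$ on which $F$ is a circle
bundle. We call this component a \emph{tube}.

To each sheet of $\widetilde M$ over each piece we assign, equivariantly,
a point of $H$, called its \emph{label}. A lift of a box then has an
initial label $p^-$ and a final label $p^+$. For the box of a tube we
have $p^+=\gamma p^-$, where $\gamma\in\Gamma$ generates the stabilizer
of the lifted tube. If $\gamma\neq1$, we choose $p^-$ on the axis of
$\gamma$, so that all labels of the lifted tube lie on this axis. Let
$\omega_y\in\I_1(X_i)$ be the sum, over all the boxes, of the
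projections of the geodesic segments $[p^-,p^+]$.

A \emph{resolution} of $F^{-1}(y)$ is a choice, at each vertex, of a
bijection from the incoming to the outgoing edges. It splits the edges
and circles of the fiber into oriented closed curves. Its
\emph{tightening} is the sum of the closed geodesics of $X_i$ which are
freely homotopic to the images of the essential ones among these
curves. Let $\Theta(y)\subset\I_1(X_i)$ be the set of the tightenings of
all resolutions of $F^{-1}(y)$. For a regular value $y$ this set has a
single element, which we denote by $\theta(y)$.

\begin{lem}\label{local}\noindent
\begin{enumerate}[\rm (1)]
\item If $y'\in U_y$, then $\Theta(y')\subset\Theta(y)$. In particular,
$\theta$ is constant on each region.
\item We have $1\leq|\Theta(y)|\leq E!$.
\item If $\ell\in\Theta(y)$, then $\omega_y-\ell$ bounds an integral
current of mass at most $2E\Lambda$.
\end{enumerate}
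\end{lem}
\begin{proof}
The fiber over $y'\in U_y$ passes through each box exactly once.
Following the curves of one of its resolutions from each singular box
to the next one, we obtain a resolution of $F^{-1}(y)$. We say that the
latter is \emph{induced} by the former. The curves which miss all boxes
are not essential. The conjugacy class in $\Gamma$ of any other curve
is determined by its cyclic sequence of boxes, because $\widetilde M$
is trivialized over the pieces. So the two resolutions have the same
tightening. This proves (1).

A resolution is a permutation of the edges, so $|\Theta(y)|\leq E!$. By
Sard's theorem $U_y$ contains a regular value, so $\Theta(y)$ is not
empty. This proves (2).

For (3), the segment of a tube is already a closed geodesic or a point.
Consider a curve of the resolution which passes through $k\geq1$
singular boxes. Its segments lift to a broken geodesic with vertices
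$p_0,\dots,p_k=\gamma p_0$. Take $q$ on the axis of $\gamma$, or $q=p_0$
if $\gamma=1$. The closed polygon $p_0,\dots,p_k,\gamma q,q$ bounds a sum
of $k+1\leq2k$ straight triangles. In $X_i$ its sides $[p_k,\gamma q]$
and $[q,p_0]$ cancel, and $[q,\gamma q]$ becomes the closed geodesic.
Summing over the curves gives (3).
\end{proof}

\subsection*{Step 4}
Now we join the cycles of Step 3 into a sweepout.

\begin{lem}\label{straighten}
There is a constant $B=B(m,E)$ with the following property. Suppose
that for every $y\in Y$ we are given an element $\ell(y)\in\Theta(y)$
and an open neighborhood $O_y\subset U_y$ of $y$. Then there are a
triangulation of $Y$, a point $y(a)\in Y$ for each vertex $a$, and a
$B$-sweepout $T$ of $X_i$, such that the closed star $\St(a)$ lies in
$O_{y(a)}$ and $T(a)=\ell(y(a))$.
\end{lem}
\begin{proof}
Fix a finite subcover of $\{O_y\}$, so that only finitely many boxes
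are involved. Edgewise subdivisions of a fixed triangulation give
arbitrarily fine smooth triangulations of $Y$ with uniformly bounded
valence. By a small isotopy we make all their simplices transverse to
$F$. Take a fine triangulation of this kind, and for each vertex $a$
choose a set $O_{y(a)}$ of the subcover containing $\St(a)$.

For each vertex $a$ and each box $b$ of $y(a)$ we choose $t\in(0,1)$ so
that the sets $b(\St(a)\x\{t\})$ are pairwise disjoint. These choices
can be made one at a time. Indeed, the number of earlier sets which can
meet $b(\St(a)\x[0,1])$ is bounded independently of the mesh. Each of
them excludes a set of values of $t$ whose diameter tends to zero
uniformly with the mesh. So some value of $t$ remains if the mesh is
small enough. We thicken the chosen sets to pairwise disjoint
\emph{slabs} $b(\St(a)\x[t_0,t_1])$, where $0<t_0<t_1<1$ depend on $a$
and $b$.

Let $\tilde x\in\widetilde M$ lie over $x\in F^{-1}(\St(a))$. We define
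a weighted list $\lambda_a(\tilde x)$ of labels belonging to $y(a)$. If
$x$ is in a piece, the list is the label of the sheet of $\tilde x$,
with weight $1$. If $x=b(u,t)$ is in a box, the list is $(p^-,p^+)$ with
weights $(1-\xi,\xi)$. Here $\xi=0$ for $t\leq t_0$, $\xi=1$ for
$t\geq t_1$, and $\xi$ is linear in between. Points of weight zero are
ignored. So outside the slabs of $a$, the list consists of a single,
locally constant label.

Order the vertices of $Y$. Suppose that $F(x)$ has barycentric
coordinates $\beta_0,\dots,\beta_j$ in a simplex with vertices
$a_0<\dots<a_j$. Concatenate the lists $\lambda_{a_k}(\tilde x)$,
multiplying the weights of the $k$-th list by $\beta_k$. Let
$\tilde g(\tilde x)$ be the point of the straight simplex of the
resulting list whose barycentric coordinates are these weights. The map
$\tilde g\co\widetilde M\to H$ is equivariant and locally Lipschitz. It
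descends to a Lipschitz map $g\co M\to X_i$, which is homotopic to
$\psi$ along geodesics.

For a simplex $\tau$, the preimage $F^{-1}(\tau)$ is a compact manifold
with corners. We orient it by taking the orientation of $\tau$ first
and that of the fiber last. Then
\[
T_0(\tau)=g_\#[F^{-1}(\tau)]
\]
defines a chain map with $T_0[Y]=(\deg\psi)[X_i]$, and
$T_0(a)=\omega_{y(a)}$ for every vertex $a$.

We estimate the mass of $T_0(\tau)$ for $\tau=[a_0,\dots,a_j]$ with
$j\geq1$. On the part of $F^{-1}(\tau)$ outside the slabs of
$a_0,\dots,a_j$, the map $g$ locally factors through the
$j$-dimensional simplex $\tau$. So this part contributes nothing. Now
consider the part $b(\tau\x[t_0,t_1])$ of a slab of $a_k$, and lift it
to $\widetilde M$. Since the slabs are disjoint, each of the other
lists is a single constant label on it. The weights
\[
(\beta_0,\dots,\beta_{k-1},\,\beta_k(1-\xi),\,\beta_k\xi,\,
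\beta_{k+1},\dots,\beta_j)
\]
map its interior diffeomorphically onto the interior of $\Delta^{j+1}$.
So, up to sign, the slab contributes one straight $(j+1)$-simplex. It
remains to bound the number of slabs whose contribution is nonzero.

Each of these slabs meets exactly one circle of the regular fiber
$F^{-1}(a_0)$. Call a circle of this fiber \emph{exceptional} if it
passes through a singular box of one of $y(a_0),\dots,y(a_j)$. There
are at most $(j+1)E$ exceptional circles. They meet at most $(j+1)E$ of
our slabs in singular boxes, and at most $(j+1)^2E$ of our slabs in
tubes.

Any other slab lies in a tube and meets a circle $C$ which is not
exceptional. If $C$ is not essential, then the consecutive labels $p^-$
and $p^+$ of the slab coincide, so the simplex has volume zero. Suppose
that $C$ is essential. Then for every $l$ it lies in a tube of
$y(a_l)$, because otherwise it would lie in a single piece. The lifted
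slab meets one lift of $C$, and all vertices of its simplex are labels
of lifted tubes containing this lift. So all these vertices lie on the
axis of the stabilizer of the lift, and again the volume is zero. Hence
\[
\mass(T_0\tau)\leq(m+1)(m+2)E\Lambda.
\]

Finally, by Lemma~\ref{local}(3) there are currents $h_a$ with
$\del h_a=T_0(a)-\ell(y(a))$ and $\mass(h_a)\leq2E\Lambda$. Put
$T(a)=\ell(y(a))$ on the vertices, $T[a,a']=T_0[a,a']+h_a-h_{a'}$ on the
edges, and $T=T_0$ in dimensions at least two. This is the required
sweepout.
\end{proof}

For the rest of the proof we fix this $B$, and we discard the finitely
many $X_i$ to which Lemma~\ref{systolic} does not apply.

\subsection*{Step 5}
In the last step we confine the nondegenerate simplices to the
neighborhood of a finite set.

\begin{lem}\label{criterion}
Let $V\subset Y$ be finite, and let $Y-V$ be the disjoint union of
subsets $Y_0,\dots,Y_{m-1}$. Suppose that there are elements
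$\ell(y)\in\Theta(y)$ for $y\in Y-V$, such that the restriction of
$\ell$ to each $Y_k$ is locally constant. Then
$|V|\geq c_Bs_i^m/E!$.
\end{lem}
\begin{proof}
For $y\in V$ choose any $\ell(y)\in\Theta(y)$. Fix a metric on $Y$. For
each $y$ let $O_y$ be an open ball centered at $y$, so small that the
ball $2O_y$ of twice the radius has the following properties. It lies
in $U_y$, it contains no point of $V-\{y\}$, and if $y\in Y_k$, then
$\ell$ is constant on $2O_y\cap Y_k$. Let $T$ be the sweepout given by
Lemma~\ref{straighten}.

If $a$ and $a'$ are adjacent vertices, then $O_{y(a)}$ meets
$O_{y(a')}$. So one of the points $y(a)$ and $y(a')$ lies in the doubled
ball of the other. If both points belong to the same $Y_k$, it follows
that $T(a)=T(a')$. Therefore each nondegenerate $m$-simplex has a vertex
$a$ with $y(a)\in V$. For any other vertex $a'$ of this simplex, either
$y(a')=y(a)$ or $y(a)\notin2O_{y(a')}$. In both cases
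$y(a')\in U_{y(a)}$, so $T(a')\in\Theta(y(a))$ by Lemma~\ref{local}(1).
Thus $W(T)\subset\bigcup_{y\in V}\Theta(y)$, and the claim follows from
Lemmas~\ref{systolic} and \ref{local}(2).
\end{proof}

We can now check the three statements of the theorem, with $E$ from
Lemma~\ref{tame} and $c=c_B/E!$.

\subsubsection*{The number of regions is at least $cs_i^m$:}
For each $y$ choose a regular value $z\in U_y$, and apply
Lemma~\ref{straighten} with $\ell(y)=\theta(z)$ and $O_y=U_y$. Since
$\theta$ is constant on each region, $|W(T)|\leq{\rm r}(F)$. Now apply
Lemma~\ref{systolic}.

\subsubsection*{The number of $0$-dimensional strata is at least $cs_i^m$:}
Take a Whitney stratification of $\Sigma(F)$ with connected strata, and
add the regions to it as open strata. The resulting Whitney
stratification of $Y$ satisfies the frontier condition, see
\cite{GWPL}. Hence every stratum $S$ lies in the closure of some
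region. Define $\ell$ on $S$ to be the value of $\theta$ on that region.
By Lemma~\ref{local}(1) we have $\ell(y)\in\Theta(y)$. Let $V$ be the
set of $0$-dimensional strata, and let $Y_k$ be the union of the strata
of codimension $k$. Each of these strata is open in $Y_k$, so
Lemma~\ref{criterion} applies.

\subsubsection*{The number of $m$-fold crossings of a Morin map is at least $cs_i^m$:}
We use only that $F$ is $E$-tame, that the vertices of its fibers have
valence at most $4$, and that the set
\[
V=\{y\in Y:e(y)\geq m\}
\]
is finite, where $e(y)$ is the number of $4$-valent vertices of
$F^{-1}(y)$. For a generic Morin map, $V$ is exactly the set of
crossings of $m$ indefinite folds.

The resolutions of $F^{-1}(y)$ form a cube $\{0,1\}^{e(y)}$. For
$y'\in U_y$, let $R_y(y')$ be the set of those which are induced by
resolutions of $F^{-1}(y')$. The choices made in different pieces are
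independent, so $R_y(y')$ is a face of the cube. The set of its
tightenings is $\Theta(y')$. If $y''$ is close enough to $y'$, then away
from the critical points over $y'$, the fiber over $y''$ runs parallel
to the fiber over $y'$. So a resolution over $y''$ and the resolution it
induces over $y'$ pass through the boxes of $y$ in the same order. Hence
\begin{equation}\label{eq:faces}
R_y(y'')\subset R_y(y')\qquad\text{for all $y''$ close enough to $y'$.}
\end{equation}

Put $Z_0=Y$, and let $Z_{k+1}$ be the set of points of $Z_k$ at which
$\Theta|_{Z_k}$ is not locally constant. We claim that
$\dim R_y(y')\geq k$ for all $y'\in U_y\cap Z_k$. This is clear for
$k=0$. If $y'\in U_y\cap Z_{k+1}$, then arbitrarily close to $y'$ there
are points $y''\in Z_k$ with $\Theta(y'')\neq\Theta(y')$. For such
points the inclusion \eqref{eq:faces} is strict, and the claim follows
by induction.

Taking $y'=y$, we see that $Z_m\subset V$. So the sets
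$Y_k=Z_k-(Z_{k+1}\cup V)$, where $0\leq k\leq m-1$, form a partition of
$Y-V$, and $\Theta$ is locally constant on each of them. Choose
$\ell(y)\in\Theta(y)$ depending only on the set $\Theta(y)$. Then
Lemma~\ref{criterion} gives $|V|\geq cs_i^m$. This completes the proof
of Theorem~\ref{main}.
\end{proof}

\begin{rem}
The proof of (1) shows more. The regular fibers of a generic map
$X_i\to\R^m$ represent at least $cs_i^m$ different free homotopy classes
of oriented links, even after their null-homotopic components are
deleted.
\end{rem}

\subsection{The upper bounds and the corollaries}

\begin{proof}[Proof of Theorem~\ref{upper}]
Give $M$ a real analytic structure, and cover it by the interiors of
finitely many closed unit balls in analytic charts. On each ball
consider the bump function $\chi(x)=\exp(-1/(1-|x|^2))$, extended by
zero. Fix an analytic map $F_0\co M\to\R^m$. On an $s$-sheeted covering
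$\pi\co M'\to M$ we have $O(s)$ lifted balls $Q$, with lifted bump
functions $\chi_Q$. Consider the maps
\[
F=F_0\circ\pi+\sum_Q\chi_QP_Q,
\]
where $P_Q$ is a polynomial map to $\R^m$ of degree at most $N$ in the
coordinates of $Q$. If $N=N(m)$ is large enough, then by varying the
$P_Q$ we can prescribe the jets of $F$ at any $m+1$ distinct points, up
to the order used in the definition of generic maps. By the parametric
transversality theorem, $F$ is generic for almost all choices of the
$P_Q$. Fold maps form an open set. So if $M$ has a fold map, then we can
take $F_0$ to be one, and $F$ is a fold map when the $P_Q$ are small.

The intersection of two of the balls in $M$ has finitely many
components. Hence all the restrictions $F|_Q$, for all coverings,
belong to one family of maps which is definable in the o-minimal
structure $\R_{\rm an,exp}$ of \cite{DM}. Thus $\Sigma(F)$ is a union of
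$O(s)$ members of one definable family of subsets of $\R^m$. By
\cite{Ba}, the complement of the union of $k$ members of a fixed
definable family in $\R^m$ has $O(k^m)$ components. So
${\rm r}(F)=O(s^m)$.

Since $F$ is generic, there are finitely many $m$-tuples of distinct
critical points with a common value. Those in a product
$Q_1\x\dots\x Q_m$ of lifted balls form a finite member of a fixed
definable family, so their number is uniformly bounded. There are
$O(s^m)$ such products, and hence ${\rm d}(F)=O(s^m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{urc}]
The given manifold has a connected finite covering $M'$ with a map
$M'\to X$ of degree $k\neq0$. Let $M_i$ be a component of the pull-back
of $X_i$ to $M'$, and let $s_i'\leq s_i$ be its number of sheets over
$M'$. The map $M_i\to X_i$ has degree $ks_i'/s_i\neq0$, so
Theorem~\ref{main} applies to $M_i$. Since this degree is an integer,
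$s_i'\geq s_i/|k|$. Therefore the number of sheets of $M_i$ over the
given manifold is comparable to $s_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{four}]
Let $M_i$ be the coverings just constructed for a hyperbolic
URC-manifold of dimension four. Their volumes are comparable to $s_i$,
so the first statement follows from Theorems~\ref{main}(3) and
\ref{upper}.

For the second statement, let $f\co S^4\to\R^3$ be the restriction of
the projection $\R^3\x\R^2\to\R^3$. It is a trivial circle bundle over
the open unit ball, and its fibers over the unit sphere are points. As
is done for links in \cite{KS}, we place the branch surface in this
bundle so that its image under $f$ is the given diagram. Let $F$ be the
composition of the branched covering with $f$.

The fibers of $F$ over the unit sphere are finite sets of critical
points. A circle fiber of $f$ meets the branch surface in at most three
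points, and in exactly three points only over the triple points of the
diagram. Since the covering is simple, each intersection point has
exactly one ramified preimage, and this is a $4$-valent vertex of the
fiber of $F$. There are no other critical points. So $F$ is $6$-tame,
the vertices of its fibers have valence at most $4$, and
$\{y:e(y)\geq3\}$ is the set of triple points. The proof of
Theorem~\ref{main}(3) applies to $F$, and it gives the claimed bound for
all large $i$.
\end{proof}

\end{document}
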